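# Maxwell Saturation for General Density Evolution and Universal Codes for Ergodic Multiuser Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spatially-coupled low-density parity-check (LDPC) codes achieve capacity under belief propagation (BP) on binary memoryless symmetric channels. Numerical work from 2011 suggested that they do the same on channels with memory and in multiuser problems. We prove this for arbitrary stationary ergodic statistics.

The main tool is a Maxwell saturation theorem for recursions on partially ordered spaces. It needs no derivatives, and it covers density evolution with arbitrary finite alphabets, local constraints, and memory. From it we obtain a single sequence of regular coupled codes that approaches the Slepian–Wolf limits under joint BP decoding for all stationary ergodic sources simultaneously. The same codes approach the symmetric information rate of every ergodic binary-input channel and the whole uniform-input region of every ergodic multiple-access channel. For fixed degrees, we prove the replica formula for the conditional entropy. We also show that the coupled BP threshold saturates to the maximum-a-posteriori (MAP) threshold, in particular on Gaussian intersymbol-interference and multiple-access channels.

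**Index Terms.** Channels with memory, Maxwell saturation, multiple access, potential functions, spatial coupling, universal codes.

## I. Introduction

Coupling LDPC codes along a terminated chain [1] raises their BP threshold to the MAP threshold of the uncoupled code on the erasure channel [2]. It also yields codes that approach capacity universally over binary memoryless symmetric (BMS) channels [3]. The same behavior was observed for intersymbol-interference (ISI) channels, multiple-access channels (MACs), and correlated sources [5]–[8]. Universality is especially valuable in these problems, because a code optimized for one impulse response or one set of user gains can perform poorly for another.

Yedla, Jian, Nguyen, and Pfister [4] sought one proof that would settle all such conjectures. They found it for scalar recursions, where they showed that the coupled fixed point is governed by the minimizers of a potential function. They called this *Maxwell saturation* and left its extension to vectors and densities open. In the problems above, density evolution (DE) is typically scalar only for erasure noise.

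In this paper, we prove Maxwell saturation for general DE. Conditional entropy supplies the potential, and an order inequality for conditional entropy replaces the second-derivative bounds of earlier proofs. The resulting error term does not depend on the channel at all. This allows us to treat every stationary ergodic source or channel with one code.

### A. Notation

We write $[m:n]=\{m,\dots,n\}$. Entropies are in bits and $h_2$ is the binary entropy function. An order-preserving map is called isotone. For channels, $x\preceq x'$ means that $x'$ is a degraded version of $x$. A convex combination of channels selects one of them at random and reveals the selection. The channel $x\circledast y$ outputs conditionally independent observations from $x$ and $y$.

### B. Outline

Section II states the main results and reviews earlier work. Sections III and IV prove Maxwell saturation, and Section V verifies its hypotheses for DE. Section VI proves universality. Section VII treats the conditional entropy and the MAP threshold, and Section VIII gives applications. Two lemmas on finite graphs are proved in the appendices.

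## II. Maxwell Saturation and Universality

### A. Problem Statement and Main Results

Let $\mathcal X$ be a compact metrizable convex subset of a locally convex space. It carries a closed partial order $\preceq$ that is preserved by convex combinations and has least and greatest elements $\mathbf 0$ and $\mathbf 1$. Let $\langle x,y\rangle$ be a continuous symmetric function on $\mathcal X^2$, affine in each argument and extended bilinearly to differences. We assume that $\langle\mathbf 0,y\rangle=0$, that $|x|\triangleq\langle x,\mathbf 1\rangle$ is strictly isotone, and that

$$\langle x'-x,\;y'-y\rangle\ge0\qquad\text{if }x\preceq x'\text{ and }y\preceq y'.\tag{1}$$

Put $\kappa\triangleq\langle\mathbf 1,\mathbf 1\rangle$.

**Definition 1.** An *update* consists of an isotone map $f\colon\mathcal X\to\mathcal X$ and an upper semicontinuous function $F\colon\mathcal X\to\mathbb R$ such that $\{(x,y):x\preceq f(y)\}$ is closed and

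$$F(y')\ge F(y)+\langle f(y),\,y'-y\rangle\qquad\text{if }y\preceq y'\text{ or }y'\preceq y.\tag{2}$$

An *admissible system* is a pair of updates $(f,F)$ and $(g,G)$ in which $g$ and $G$ are continuous.

The uncoupled recursion iterates $h\triangleq f\circ g$. The coupled recursion with length $N$ and width $w$ is

$$x_i^{(\ell)}=\frac1w\sum_{j=i-w+1}^{i}v_j^{(\ell)},\qquad y_j^{(\ell)}=\frac1w\sum_{i=j}^{j+w-1}g\big(x_i^{(\ell)}\big),\qquad v_j^{(\ell+1)}=f\big(y_j^{(\ell)}\big),\tag{3}$$

for $j\in[1:N]$ and $i\in[1:M]$, where $M=N+w-1$. We start from $v_j^{(0)}=\mathbf 1$ on $[1:N]$ and hold $v_j=\mathbf 0$ elsewhere. The iterates decrease to a fixed point, marked by the superscript $(\infty)$. The *potential* is

$$U(x)\triangleq\langle x,g(x)\rangle-G(x)-F(g(x)).$$

Let $\mathcal F$ be the set of $x$ for which some sequence satisfies $y_n\to g(x)$ and $f(y_n)\to x$. It contains the fixed points of $h$, and nothing else when $f$ is continuous. Define

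$$\Psi\triangleq\min_{\mathcal F}U,\qquad\mathcal M\triangleq\{x\in\mathcal F:U(x)=\Psi\},\qquad\mathcal P\triangleq\{x:x\preceq h(x)\}.$$

Lemma 1 below shows that $\mathcal M$ has maximal elements and that these are fixed points. The first two theorems place the coupled fixed point between minimizers of the potential.

**Theorem 1.** *Consider an admissible system. For every $a\in\mathcal P$ and $w\ge1$, there is a $b_w\in\mathcal F$ with*

$$a\preceq b_w,\qquad U(b_w)\le U(a)+\frac\kappa w,$$

*such that $v_j^{(\infty)}\preceq b_w$ and $x_i^{(\infty)}\preceq b_w$ for all $N,i,j$. If $a$ is a maximal element of $\mathcal M$, then $b_w\to a$ as $w\to\infty$.*

**Theorem 2.** *Consider an admissible system, a fixed $w$, and a fixed point $a\in\mathcal M$. For each $N$ there are $z_i\preceq x_i^{(\infty)}$, $i\in[1:M]$, such that every open set containing $\{c\in\mathcal M:c\preceq a\}$ contains all but $o(N)$ of the $z_i$.*

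In particular, suppose that $\mathcal M=\{x^*\}$. Then, for any neighborhood of $x^*$ and all large $w$, all but $o(N)$ of the $x_i^{(\infty)}$ lie in that neighborhood.

We now describe the coding problem. A *source* is a stationary ergodic process $(X_{1,t},\dots,X_{K,t},Y_t)_{t\in\mathbb Z}$. The $X_{k,t}$ are the bits of user $k$, and $Y_t$ takes values in a standard Borel space. The decoder knows the law of the source. It observes $Y$ and the syndromes $S$ of the $K$ users. For $T\subseteq[1:K]$, let $\bar H_T$ be the limit of $\frac1nH(X_T\mid X_{T^c},Y)$, with all three processes restricted to $n$ consecutive times. Channel coding is a special case (Section VIII).

**Definition 2.** Fix degrees $d_k,r_k\ge2$, put $\rho_k=d_k/r_k$, and let $n$ be a multiple of $w\prod_kr_k$. Divide the times $[1:nN]$ into $N$ consecutive segments of length $n$. The codes of the users are drawn independently, as follows.

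1. Each bit of user $k$ has $d_k$ sockets. Each position $i\in[1:M]$ has $n\rho_k$ parity checks with $r_k$ entries each.
2. The entries at position $i$ are labeled by a uniformly random word in which each element of $[i-w+1:i]$ occurs equally often.
3. For $j\in[1:N]$, the entries labeled $j$ are matched uniformly at random to the sockets in segment $j$. The other entries stay empty.

The syndrome rate is $\rho_k(1+\frac{w-1}N)$. The case $N=w=1$ is the uncoupled regular ensemble.

The joint BP decoder starts from uniform bit-to-check messages and runs for $\ell$ rounds. Checks use the sum-product rule. A socket at time $t$ takes the conditional law of the bits in the window $[t-\ell:t+\ell]$ given $Y$ in that window. It reweights this law by the check messages at all other sockets in the window and sends the marginal of its own bit. Final decisions use all sockets, and windows are truncated at the ends of the block. For fixed $\ell$, the cost is linear in $n$. For a given code, let $P_n^{(\ell)}$ be the expected number of wrong bits divided by $nN$.

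**Theorem 3.** *Let $0<\delta\le\frac12$ and $\rho_k\le1$. Suppose that*

$$d_k\ge4+\frac{12}\delta\,\ln\frac e\delta\,\ln\frac4{\rho_k}\quad\text{for all }k,\qquad w>\frac{4\sum_kd_k}{\delta\min_k\rho_k}.$$

*Fix any $N$ and draw one code for each $n$. With probability one, this sequence satisfies $\lim_{\ell\to\infty}\limsup_{n\to\infty}P_n^{(\ell)}=0$ simultaneously for all sources with*

$$\bar H_T\le(1-\delta)\sum_{k\in T}\rho_k\qquad\text{for all }T\subseteq[1:K].\tag{4}$$

As $\delta\to0$ and $N/w\to\infty$, condition (4) becomes the Slepian–Wolf region [26]. No mixing assumption is made, and the code parameters do not depend on the memory of the source.

For arbitrary degrees, let $\mathcal E_{N,w}(n)$ be the ensemble average of $\frac1{nN}H(X\mid Y,S)$ over the block. Let $U$ be the potential of the joint decoder, which is given explicitly in (6).

**Theorem 4.** *For every source and all $d_k,r_k\ge2$,*

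$$\lim_{n\to\infty}\mathcal E_{1,1}(n)=-\Psi=-\min_{x\in\mathcal X}U(x).$$

Theorem 5 in Section VII combines Theorems 1 and 4 to identify the coupled BP threshold with the uncoupled MAP threshold.

### B. History and Motivation

The form of $U$, the comparison with a one-sided chain, and the energy argument behind Theorem 2 come from the scalar theory in [4]. Threshold saturation was proved by this method for vector recursions in [9] and for BMS channels in [10]. Lyu and He [12] treat symmetric memoryless channels over $\mathbb F_q$. For scalar systems, Kudekar, Richardson, and Urbanke [11] showed that monotonicity can replace smoothness. Our telescoping sum is in the spirit of their spatial integration.

Saturation and universality were observed numerically for Gaussian ISI channels in [6] and for the Gaussian MAC in [7]. Proofs for erasure versions appear in [4], [9], [13]. The closest recent work is by Kasai [14], who proves a capacity result for coupled MacKay–Neal codes on additive two-state symmetric Markov noise. That paper uses block conditional entropy as the primitive of the detector, as we do. It controls second derivatives by a contraction estimate specific to that channel. Theorem 1 needs no such estimate.

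Among other code families, Shuval and Tal [15] construct universal polar codes for hidden Markov processes under a forgetfulness condition. Reed–Muller codes on finite-state channels are treated in [16].

For Markov channels, the entropy in Theorem 4 was calculated by Mori and Tanaka [17] with the replica method. Our proof adapts the interpolation method [18], [20] and the pinning lemma [21]. It also uses the idea of Giurgiu, Macris, and Urbanke [19] that coupled codes can determine the entropy of uncoupled ones. DE with windowed detection is due to [22]. To make one code sequence work for all sources, we borrow a subsampling idea from Katz and Trevisan [23].

### C. Some Important Details

Monotone sequences in $\mathcal X$ converge, since any two limit points dominate each other. Every update is continuous along decreasing sequences. Indeed, if $y_n\downarrow y$, then $z=\lim f(y_n)$ satisfies $f(y)\preceq z\preceq f(y_n)$, and closedness gives $z\preceq f(y)$. This is why the limit of (3) is a fixed point.

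By (1) and (2), $F$ and $G$ are isotone and hence bounded. Thus $U$ is bounded and lower semicontinuous. The sets $\mathcal F\subseteq\mathcal P$ are compact, and $\mathbf 0\in\mathcal P$.

Let $\mathsf T$ be the map $\boldsymbol x^{(\ell)}\mapsto\boldsymbol x^{(\ell+1)}$ in (3). With $y_j$ computed from $\boldsymbol x$ as in (3), define the coupled potential

$$U_{\mathrm c}(\boldsymbol x)\triangleq\sum_{i=1}^M\big(\langle x_i,g(x_i)\rangle-G(x_i)\big)-\sum_{j=1}^NF(y_j).$$

**Lemma 1.**

1. *If $\mathsf T\boldsymbol x\preceq\boldsymbol x$ or $\boldsymbol x\preceq\mathsf T\boldsymbol x$ coordinatewise, then $U_{\mathrm c}(\mathsf T\boldsymbol x)\le U_{\mathrm c}(\boldsymbol x)$.*
2. *If $x$ is comparable with $h(x)$, then $U(x)\ge\Psi$.*
3. *The set $\mathcal M$ has a maximal element, and every maximal element is a fixed point.*

*Proof.* Write $\boldsymbol x'=\mathsf T\boldsymbol x$, $u_i=g(x_i)$, and $u_i'=g(x_i')$. By (2),

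$$G(x_i')\ge G(x_i)+\langle u_i,x_i'-x_i\rangle,\qquad\sum_jF(y_j')\ge\sum_jF(y_j)+\sum_i\langle x_i',u_i'-u_i\rangle.$$

Substituting both into $U_{\mathrm c}(\boldsymbol x')$ proves part 1. The case $N=w=1$ gives $U(h(x))\le U(x)$ whenever $x$ and $h(x)$ are comparable.

If $h(x)\preceq x$, the iterates decrease to a fixed point of potential at most $U(x)$. If $x\in\mathcal P$, then $h$ preserves the compact set $\{x'\in\mathcal P:x'\succeq x,\ U(x')\le U(x)\}$. A maximizer of $|x'|$ on this set is a fixed point. This shows that $\mathcal F\ne\emptyset$ and proves part 2. It also shows that every element of $\mathcal M$ lies below a fixed point in $\mathcal M$. Any maximizer of $|x|$ on the compact set $\mathcal M$ is maximal, so part 3 follows. ∎

## III. Proof of Theorem 1

Run (3) on all of $\mathbb Z$. Hold $v_j=a$ for $j\le0$, and update every $j\ge1$ from the initial value $\mathbf 1$. Since $a\preceq h(a)$, induction shows that the iterates dominate $a$, are nondecreasing in $j$, and are nonincreasing in $\ell$. They also dominate the iterates of every finite chain.

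Denote the limit by $(v_j,x_i,y_j)$ and put $u_i=g(x_i)$. We have $v_j=f(y_j)$ for $j\ge1$ and $v_j\preceq f(y_j)$ for all $j$. Let $b=\lim_{j\to\infty}v_j$. Then $x_i\uparrow b$ and $y_j\uparrow g(b)$, so $b\in\mathcal F$. Moreover, $b$ dominates $a$ and the fixed point of every finite chain.

It remains to bound $U(b)$. The moving averages satisfy

$$x_i-x_{i-1}=\tfrac1w(v_i-v_{i-w}),\qquad y_{i+1}-y_i=\tfrac1w(u_{i+w}-u_i).$$

Apply (1) to the pairs $v_i\preceq\mathbf 1$ and $\mathbf 0\preceq v_{i-w}$. This gives

$$\langle u_i-u_{i-1},\,v_i-v_{i-w}\rangle\le\langle u_i-u_{i-1},\,\mathbf 1-\mathbf 0\rangle=|u_i|-|u_{i-1}|.$$

Using this bound, (2), and $v_i\preceq f(y_i)$, we obtain

$$\begin{aligned}G(x_i)-G(x_{i-1})&\ge\tfrac1w\langle u_i,\,v_i-v_{i-w}\rangle-\tfrac1w\big(|u_i|-|u_{i-1}|\big),\\F(y_{i+1})-F(y_i)&\ge\tfrac1w\langle v_i,\,u_{i+w}-u_i\rangle.\end{aligned}$$

The two pairings on the right add up to $c_i-c_{i-w}$, where $c_i=\langle u_{i+w},v_i\rangle$. We have $c_i=\langle g(a),a\rangle$ for $i\le-w$, and $c_i\to\langle g(b),b\rangle$ as $i\to\infty$. Summing over $i\ge-w$, and using that $F$ and $G$ are isotone, we find

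$$G(b)-G(a)+F(g(b))-F(g(a))\ge\langle g(b),b\rangle-\langle g(a),a\rangle-\frac\kappa w.$$

This is $U(b)\le U(a)+\kappa/w$, so we take $b_w=b$.

If $a\in\mathcal M$, every limit point of $b_w$ lies in $\mathcal F$, dominates $a$, and has potential at most $\Psi$. If $a$ is maximal in $\mathcal M$, that limit point must be $a$. ∎

## IV. Proof of Theorem 2

The function $F$ need not be convex. The following substitute is enough.

**Lemma 2.** *If $y_1\preceq\dots\preceq y_m$, then $F(\frac1m\sum_iy_i)\le\frac1m\sum_iF(y_i)$.*

*Proof.* Apply (2) from an interior point of a segment with comparable endpoints to each endpoint. This shows that $F$ is convex on such a segment. The mean of $y_1,\dots,y_{m-1}$ lies below $y_m$, so induction applies. ∎

*Proof of Theorem 2.* Iterate $\mathsf T$ from $(a,\dots,a)$. The first iterate lies below both $(a,\dots,a)$ and $\boldsymbol x^{(0)}$. Hence the iterates decrease to a fixed point $\boldsymbol z\preceq\boldsymbol x^{(\infty)}$ with $z_i\preceq a$. Let $y_j$ and $v_j$ be the associated sequences.

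Call a sequence *bell-shaped* if it is symmetric about a center and nondecreasing toward it. Isotone maps preserve this property, and so does setting the entries outside a symmetric interval to $\mathbf 0$. Moving averages preserve it too, because sliding a window toward the center replaces one entry by another that is at least as central. Therefore $(z_i)$ and $(v_j)$ are bell-shaped, and the entries of each are totally ordered.

Lemma 2 now gives $\sum_jF(y_j)\le\sum_iF(g(z_i))+O(1)$, where $O(1)$ is bounded in $N$. With Lemma 1 and lower semicontinuity, this yields

$$\sum_{i=1}^MU(z_i)\le U_{\mathrm c}(\boldsymbol z)+O(1)\le U_{\mathrm c}(a,\dots,a)+O(1)=M\Psi+O(1).\tag{5}$$

For $i\in[1:N]$, let $\omega_i$ be the largest absolute difference between $|v_i|$ and $|v_j|$ for $j\in[i-w+1:i+w-1]$. The sequence $|v_j|$ has total variation at most $2\kappa$, so $\sum_i\omega_i\le4w\kappa$.

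Consider a sequence of pairs $(N,i)$ along which $\omega_i\to0$ and $v_i\to c$. The neighboring $v_j$ are comparable with $v_i$, and $|\cdot|$ is strictly isotone, so they also tend to $c$. Hence $z_i\to c$, $y_i\to g(c)$, and $f(y_i)\to c$. It follows that $c\in\mathcal F$ and $c\preceq a$.

Let $O$ be an open set as in the theorem. Choose $\gamma>0$ such that $U\ge\Psi+2\gamma$ on the compact set $\{c\in\mathcal F:c\preceq a\}\setminus O$. For each $\epsilon>0$, there is an $\omega>0$, independent of $N$, such that

$$\omega_i<\omega\quad\Longrightarrow\quad U(z_i)\ge\Psi-\epsilon+\gamma\,\mathbb 1\{z_i\notin O\}.$$

Otherwise, a convergent sequence of counterexamples would contradict the previous paragraph and lower semicontinuity. All but $O(1)$ indices satisfy $\omega_i<\omega$. By (5), at most $\epsilon M/\gamma+O(1)$ of the $z_i$ lie outside $O$. Since $\epsilon$ is arbitrary, the theorem follows. ∎

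## V. Density Evolution as an Admissible System

### A. General Components

Consider $K$ edge types. Type $k$ has a finite alphabet, a prior $p_k$ of full support, and a weight $d_k>0$. We identify a channel of type $k$ with the law of its posterior, which is a probability measure on the simplex with mean $p_k$. Let $\mathcal X$ be the set of $K$-tuples of channels, with the weak topology and the degradation order. The tuples $\mathbf 0$ and $\mathbf 1$ consist of perfect and useless channels, respectively.

By Blackwell's theorem [24], $c\preceq c'$ holds exactly when $\int\psi\,dc\le\int\psi\,dc'$ for every continuous concave $\psi$. Thus the order is closed and is preserved by mixtures. Let $H(c)$ be the entropy of the input of $c$ given its output, and define

$$\langle x,y\rangle\triangleq\sum_kd_k\,H(x_k\circledast y_k).$$

**Definition 3.** A *component* is a stationary sequence of cells $(X_t,Y_t)$ together with a density $\lambda>0$. The observation $Y_t$ determines a list of typed sockets, of bounded length, and $X_t$ assigns a symbol to each socket. The expected number of type-$k$ sockets in a cell that carry the symbol $\alpha$ must equal $d_kp_k(\alpha)/\lambda$. The component is *memoryless* if its cells are independent.

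Given $y\in\mathcal X$, observe each type-$k$ socket independently through $y_k$, and call the outputs $Z$. For a socket $s$ of cell $0$, let $\mu_s^L$ be the posterior of its symbol given the observations of cells $-L,\dots,L$ and the outputs at all their other sockets. For $0\le L\le\infty$, put

$$f^{[L]}(y)_k\triangleq\frac\lambda{d_k}\,\mathbb E\sum_{s\text{ of type }k}\delta_{\mu_s^L},\qquad f\triangleq f^{[\infty]},\qquad F(y)\triangleq\lim_{n\to\infty}\frac\lambda nH(X_1^n\mid Y_1^n,Z_1^n).$$

The map $f$ is the DE update of the component. The limit defining $F$ exists and is an infimum, by subadditivity.

**Lemma 3.** *The pairing satisfies the assumptions of Section II. Every component defines an update, and $f$ and $F$ are continuous for a memoryless component.*

*Proof.* A channel $c$ with prior $p$ can be realized by outputting $\mu$ with law $\frac{\mu(\alpha)}{p(\alpha)}c(d\mu)$ on input $\alpha$. With this realization, the pairing is the integral of a continuous function against a product of channel laws. Conditionally on $Y$, the same holds for the block entropies and for $\int\psi\,df^{[L]}(y)_k$ with $\psi$ continuous. In each case the integrand is the total mass of an unnormalized posterior times a bounded continuous function of its normalization, so it is continuous also where the mass vanishes.

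Hence the pairing and all $f^{[L]}$ are continuous, and $F$ is upper semicontinuous. In the memoryless case, $f=f^{[0]}$ and $F$ is a one-cell entropy, so both are continuous.

Degrading the inputs degrades the output, so each $f^{[L]}$ is isotone. Martingale convergence gives $f^{[L]}(y)\downarrow f(y)$. Therefore $x\preceq f(y)$ is the intersection of the closed conditions $x\preceq f^{[L]}(y)$ over finite $L$.

Strict concavity of entropy shows that $|x|$ is strictly isotone. Now let $y\preceq y'$. For an input $A$ with law $\mu$, couple the outputs of $y_k$ and $y_k'$ in a Markov chain $A\to Z\to Z'$, and put

$$\psi_k(\mu)\triangleq H(A\mid Z')-H(A\mid Z)=I(A;Z\mid Z').$$

This function is concave. Indeed, if $V$ selects the law of $A$, then

$$I(A;Z\mid Z')=I(V,A;Z\mid Z')\ge I(A;Z\mid Z',V).$$

Since $\langle x,y'-y\rangle=\sum_kd_k\int\psi_k\,dx_k$, inequality (1) follows.

To prove (2), change the channels in a block of $n$ cells from $y$ to $y'$, one socket at a time. Let $W$ contain $Y_1^n$ and the current outputs at all sockets other than $s$. Then

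$$H(X_1^n\mid W,Z_s)=H(X_s\mid W,Z_s)+H(X_1^n\mid W,X_s).$$

Only the first term depends on the channel at $s$. The change at $s$ therefore raises the entropy by $\mathbb E\psi_k(\mu)$, where $\mu$ is the posterior of $X_s$ given $W$.

This posterior is less informative than the infinite-window posterior under $y$. For cells at distance at least $L$ from the ends, it is more informative than the radius-$L$ posterior under $y'$. Apply Jensen's inequality, sum over sockets, multiply by $\lambda/n$, and let $n\to\infty$. We get

$$\langle f(y),y'-y\rangle\le F(y')-F(y)\le\langle f^{[L]}(y'),y'-y\rangle.$$

Letting $L\to\infty$ gives both cases of (2). ∎

### B. The Joint LDPC Decoder

We may assume that each source bit is marginally uniform. Otherwise, add independent uniform bits to $X$ and include them in $Y$. This preserves ergodicity and all the relevant conditional entropies, and it only relabels the BP messages.

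The source, with $d_k$ sockets on each bit of user $k$, is a component of density one. It defines $(f,F)$. The checks form a memoryless component of density $\sum_k\rho_k$, which defines $(g,G)$. A check cell belongs to user $k$ with probability proportional to $\rho_k$. It holds $r_k$ independent uniform bits and reveals $k$ and their sum. The system is admissible by Lemma 3, with $\kappa=\sum_kd_k$. Also, $f(\mathbf 0)=g(\mathbf 0)=\mathbf 0$ and $U(\mathbf 0)=0$.

For a binary channel $c$, let $\beta$ be the posterior mean of $(-1)^X$. Put $m_p(c)=\mathbb E\beta^{2p}$ and $B(c)=\mathbb E\sqrt{1-\beta^2}$. We use the standard expansion [28]

$$h_2\Big(\frac{1+\beta}2\Big)=1-\sum_{p\ge1}\gamma_p\beta^{2p},\qquad\gamma_p=\frac1{2p(2p-1)\ln2},\qquad\sum_p\gamma_p=1.$$

Biases multiply when independent bits are added, so $m_p(g(x)_k)=m_p(x_k)^{r_k-1}$. Consider a check of degree $r=r_k$ with sum $S$, and write $m_p=m_p(x_k)$. The chain rule gives

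$$\begin{aligned}H(X_1^r\mid Z,S)&=rH(x_k)-\sum_p\gamma_p(1-m_p^r),\\H(X_1\mid Z,S)&=H(x_k)-\sum_p\gamma_p(m_p^{r-1}-m_p^r).\end{aligned}$$

Consequently,

$$U(x)=\sum_k\rho_k\Phi_k(x)-F(g(x)),\qquad\Phi_k(x)\triangleq\sum_p\gamma_p\big(1-r_km_p^{r_k-1}+(r_k-1)m_p^{r_k}\big).\tag{6}$$

We also need the following elementary bounds, none of which requires channel symmetry:

$$\begin{gathered}H(c)\le B(c)\le\sqrt{H(c)},\qquad B(c\circledast c')=B(c)B(c'),\qquad f(y)_k\preceq y_k^{\circledast(d_k-1)},\\H(g(x)_k)\le(r_k-1)H(x_k),\qquad B(g(x)_k)\le(r_k-1)B(x_k).\end{gathered}\tag{7}$$

The first follows from $1-\beta^2\le h_2(\frac{1+\beta}2)\le\sqrt{1-\beta^2}$. The second is multiplicativity of the Bhattacharyya parameter. The third follows by keeping only the other sockets of the same bit. The last two follow from $1-\prod_ia_i\le\sum_i(1-a_i)$ for $a_i\in[0,1]$. Both $H$ and $B$ are continuous and isotone.

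### C. From Density Evolution to Finite Codes

Define the continuous isotone function $e(x)\triangleq\sum_kH(x_k\circledast g(x)_k)$.

**Lemma 4.** *Fix the degrees, $N$, and $w$. Almost every sequence of codes has the following property, simultaneously for all sources. If $v_j^{(\infty)}\preceq b$ for all $j$, then*

$$\limsup_{\ell\to\infty}\limsup_{n\to\infty}P_n^{(\ell)}\le e(b),\qquad\limsup_{n\to\infty}\frac1{nN}\sum_{k,t}H(X_{k,t}\mid Y,S)\le e(b).$$

*Proof.* See Appendix A. ∎

## VI. Proof of Theorem 3

Apply Theorem 1 with $a=\mathbf 0$. It gives a $b\in\mathcal P$ that dominates the coupled fixed point and satisfies $U(b)\le\kappa/w$. Put $y=g(b)$ and $H_k=H(y_k)$. By Lemma 4, it suffices to show that every $H_k$ is zero, since then $e(b)=0$.

First, we bound the check terms. The function $\varphi(u)=1-u+u\ln u$ is convex and decreasing on $[0,1]$, and $\varphi(u)\ge(1-u)^2/2$. For $u=m^{r-1}$, we have $(r-1)(1-m)\le-\ln u$. Hence

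$$1-rm^{r-1}+(r-1)m^r=1-u-(r-1)u(1-m)\ge\varphi(u).$$

Jensen's inequality in (6) now gives $\Phi_k(b)\ge\varphi(1-H_k)$.

Next, let $\eta=\delta/(6\ln(e/\delta))$. Since $\ln(6s)\le2s$ for $s\ge1$, we have $\eta\ln(e/\eta)\le\delta/2$. Thus $\varphi(\eta)\ge1-\delta/2$. Let $T=\{k:H_k\ge1-\eta\}$ be the set of users whose check messages are nearly useless. The chain rule and (7) give

$$F(y)\le\bar H_T+\sum_{k\notin T}H\big(y_k^{\circledast d_k}\big)\le(1-\delta)\sum_{k\in T}\rho_k+\sum_{k\notin T}H_k^{d_k/2}.$$

For $k\notin T$, the degree assumption implies

$$H_k^{d_k/2}\le H_k^2\exp\big(-\eta(d_k-4)/2\big)\le\rho_kH_k^2/4.$$

Substituting these bounds into (6), we obtain

$$U(b)\ge\frac\delta2\sum_{k\in T}\rho_k+\frac14\sum_{k\notin T}\rho_kH_k^2\ge\frac\delta2\sum_k\rho_kH_k^2.\tag{8}$$

Finally, $b\preceq f(y)$ and (7) give $H_k\le r_kH_k^{(d_k-1)/2}$. So either $H_k=0$ or $H_k^2\ge r_k^{-4/(d_k-3)}$. The degree assumption implies $d_k\ge4+40\ln(4/\rho_k)$. In particular, $d_k\ge60$ and

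$$\ln r_k=\ln d_k+\ln(1/\rho_k)\le(d_k-3)/10.$$

Thus $H_k\ne0$ forces $H_k^2>1/2$. Then (8) gives $U(b)\ge\delta\rho_k/4>\kappa/w$, which is a contradiction. ∎

## VII. Dependence on a Parameter

### A. Proof of Theorem 4

We need two comparisons between ensembles.

**Lemma 5.** *For every source:*

1. *$\liminf_n\mathcal E_{1,1}(n)\ge-U(x)$ for every $x\in\mathcal X$;*
2. *$\limsup_n\big(\mathcal E_{1,1}(nN)-\mathcal E_{N,w}(n)\big)\le\kappa(w-1)/N$.*

*Proof.* See Appendix B. ∎

By part 1, it remains to prove $\limsup_n\mathcal E_{1,1}(n)\le-\Psi$. Pass each bit through an independent erasure channel with erasure probability $\theta\in(0,1]$, and add the outputs $E^\theta$ to $Y$. This is again a source. Denote its quantities by $f_\theta$, $F_\theta$, $U_\theta$, and $\Psi(\theta)$. Then $\Psi(1)=\Psi$ and $\Psi(\theta)\le U_\theta(\mathbf 0)=0$.

Let $a_\theta$ be a maximal minimizer, and put $y=g(a_\theta)$, so that $a_\theta=f_\theta(y)$. Regard the erasure channel of each bit as attached to an additional socket of a new type. Lemma 3 then gives, for $\theta'>\theta$,

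$$F_{\theta'}(y)-F_\theta(y)\ge(\theta'-\theta)\sum_kH\big(X_{k,0}\mid Y,Z,E^\theta_{\sim(k,0)}\big)=(\theta'-\theta)\frac{e(a_\theta)}\theta,$$

where $\sim(k,0)$ omits the erasure output of that bit. Since $a_\theta\preceq f_{\theta'}(y)$, Lemma 1 gives

$$\Psi(\theta')\le U_{\theta'}(a_\theta)\le\Psi(\theta)-(\theta'-\theta)\,e(a_\theta)/\theta.$$

Thus $\Psi(\theta)$ is nonincreasing, and $e(a_\theta)/\theta\le-\Psi'(\theta)$ for almost every $\theta$.

For a finite code, differentiating with respect to each erasure probability gives the area identity

$$\mathcal E_{N,w}(n)=\int_0^1\frac1{\theta nN}\sum_{k,t}\mathbb E\,H(X_{k,t}\mid Y,S,E^\theta)\,d\theta.$$

The integrand is at most $K$. Take upper limits in $n$, then $N$, then $w$. By Lemma 4 and Theorem 1 with $a=a_\theta$, the upper limit of the integrand is at most $e(a_\theta)/\theta$. Fatou's lemma gives

$$\limsup_w\limsup_N\limsup_n\mathcal E_{N,w}(n)\le\int_0^1-\Psi'(\theta)\,d\theta\le-\Psi.$$

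Part 2 of Lemma 5 transfers this bound to the uncoupled ensemble along the lengths $nN$. For fixed $N$ and $w$, these lengths have bounded gaps. Adding $O(1)$ times to a block raises its expected conditional entropy by at most $O(1)$. To see this, delete the checks that touch the new bits and regroup the freed old sockets at random. By symmetry, this produces the shorter ensemble. The bound therefore holds along all lengths. ∎

### B. Threshold Saturation

Consider sources $(X,Y^\epsilon)$ indexed by a real interval. We call the family *proper* if two conditions hold for all $\epsilon<\epsilon'$. First, $Y^{\epsilon'}$ is obtained from $Y^\epsilon$ through a memoryless channel. Second, $F_{\epsilon'}(y)>F_\epsilon(y)$ whenever $f_\epsilon(y)\ne\mathbf 0$. Define

$$\epsilon^{\mathrm{MAP}}\triangleq\sup\Big\{\epsilon:\lim_n\mathcal E_{1,1}(n)=0\Big\}.$$

**Theorem 5.** *Consider a proper family and degrees $d_k\ge3$, $r_k\ge2$.*

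1. *If $\epsilon<\epsilon^{\mathrm{MAP}}$, then, for all sufficiently large $w$ and every $N$, almost every code sequence satisfies $\lim_\ell\limsup_nP_n^{(\ell)}=0$.*
2. *If $\epsilon>\epsilon^{\mathrm{MAP}}$, then, for every $w$ and all sufficiently large $N$, the ensemble-average bit error rate of every decoder stays bounded away from zero as $n\to\infty$.*

*Proof.* For part 1, Theorem 4 provides an $\epsilon'>\epsilon$ with $\Psi(\epsilon')=0$. Suppose that $x\ne\mathbf 0$ lies in $\mathcal M$ at parameter $\epsilon$. Then $x\preceq f_\epsilon(g(x))\preceq f_{\epsilon'}(g(x))$. Lemma 1 and properness give the contradiction

$$0=\Psi(\epsilon')\le U_{\epsilon'}(x)<U_\epsilon(x)=\Psi(\epsilon)\le0.$$

Hence $\mathcal M=\{\mathbf 0\}$, and Theorem 1 gives $b_w\to\mathbf 0$. By (7), each $b\in\mathcal P$ satisfies $B(b_k)\le((r_k-1)B(b_k))^{d_k-1}$. So $B(b_k)$ is either zero or at least $(r_k-1)^{-2}$. Therefore $b_w=\mathbf 0$ for large $w$, and Lemma 4 applies.

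For part 2, Theorem 4 and Lemma 5 give $\liminf_n\mathcal E_{N,w}(n)\ge-\Psi(\epsilon)-\kappa(w-1)/N$. This is positive for large $N$, and Fano's inequality completes the proof. ∎

## VIII. Applications

### A. Application to Ergodic Channels and MACs

Call a $K$-user binary-input channel *ergodic* if independent uniform input streams make $(X,Y)$ stationary and ergodic. Examples include memoryless MACs and finite ISI channels with any stationary ergodic additive noise. We regard a transmitted block as part of such a stream. Put $\bar I_T=|T|-\bar H_T$, which is the rate of $I(X_T;Y\mid X_{T^c})$.

**Corollary 1.** *Let $R_k=1-\rho_k$. Use a code sequence from Theorem 3 with uniform dithers known to the receiver. User $k$ has rate at least $R_k-(w-1)/N$. Joint BP decoding has vanishing bit error rate on every ergodic channel with*

$$\sum_{k\in T}R_k\le\bar I_T-\delta|T|\qquad\text{for all }T\subseteq[1:K].$$

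*Proof.* Each user sends a codeword plus its dither. The inputs are then independent and uniform, and the receiver computes their syndromes from the dithers. The hypothesis gives $\bar H_T\le\sum_{k\in T}\rho_k-\delta|T|$, which implies (4). ∎

For $K=1$, this is the universality over ISI channels observed in [6]. For $K=2$, it includes the universality over channel gains observed in [7]. Neither time sharing nor rate splitting is used.

**Remark.** Vanishing block error probability follows at an arbitrarily small additional rate loss. Append the checks of a high-rate expander code, which corrects a fixed fraction of errors in linear time [27], and apply Markov's inequality.

### B. Application to Gaussian ISI Channels and MACs

**Corollary 2.** *Let the inputs be independent and uniform, and let*

$$Y_t^\epsilon=\chi(X_{t-m},\dots,X_t)+\epsilon W_t,\qquad\epsilon>0,$$

*where $X_t\in\{0,1\}^K$ and the $W_t$ are independent standard Gaussian vectors. If $\chi$ depends on at least one bit of every user, then the family is proper. Hence, for $d_k\ge3$, the coupled BP threshold saturates to $\epsilon^{\mathrm{MAP}}$.*

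*Proof.* Write $Y=Y^\epsilon$, and obtain $Y'=Y^{\epsilon'}$ by adding independent noise. If $f_\epsilon(y)\ne\mathbf 0$, then some $y_k$ is imperfect. Choose a bit $A_t$ of user $k$, at a fixed delay from $t$, on which the signal at time $t$ depends. The difference of the block entropies satisfies

$$I(X_1^n;Y_1^n\mid Y_1'^{\,n},Z_1^n)\ge\sum_{t>m}I\big(A_t;Y_t\mid X_1^n\setminus A_t,\,Y_1^{t-1},\,Y_1'^{\,n},\,Z_1^n\big).$$

Away from the ends, all terms on the right are equal. With positive probability, flipping $A_t$ changes the signal at time $t$ and the outputs $Z$ do not reveal $A_t$. On this event the posterior of $A_t$ is nondegenerate, because Gaussian likelihoods are positive. The law of $Y_t$ given $Y_t'$ also depends on the signal. The common value is therefore positive, so $F_{\epsilon'}(y)>F_\epsilon(y)$. ∎

### C. Application to Other Recursions

Take $\mathcal X=[0,1]^K$ and $\langle x,y\rangle=\sum_kd_kx_ky_k$. Let $f,g$ be continuous and isotone, with $\partial_kF=d_kf_k$ and $\partial_kG=d_kg_k$. Integration along a segment proves (2). Theorems 1 and 2 therefore give Maxwell saturation for vector recursions of the kind studied in [9].

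By Lemma 3, they also apply to DE between any two components, provided one is memoryless. This includes irregular and nonbinary LDPC codes, low-density generator-matrix codes, generalized LDPC codes with a-posteriori component decoding, and sparse CDMA, all with bounded degrees. Together, these give the extensions to vectors and densities left open in [4].

## IX. Conclusions and Future Work

Maxwell saturation follows from the order inequalities (1) and (2), and conditional entropy satisfies both for every component. As a result, one sequence of coupled LDPC codes is universal under BP for stationary ergodic sources and channels with any fixed number of users.

Our results are asymptotic. The code does not depend on the source, but the decoder uses its law, and the window size and block length needed for a given error rate depend on it. We have not treated protograph coupling or the punctured systematic construction of [8]. Finite-length bounds under mixing assumptions would be a natural next step.

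## Appendix A: Proof of Lemma 4

Fix $\ell$ and a user, and choose a root bit of that user uniformly. Its BP output is computed on a tree of windows and checks of bounded size. Call the root *good* if these windows are disjoint, each lies within one segment, and no check is repeated. The *shape* of a good root records the tree, the segments of its windows, and the positions of its checks. There are finitely many shapes.

Fix a shape with $J$ windows. For a given code, let $\nu_n$ be the subprobability law of the window centers $\boldsymbol t=(t_1,\dots,t_J)$ on the event that the root is good and has this shape. Let $\bar\nu_n$ be its ensemble average.

Expose the edges of the tree one at a time. Up to $O(1/n)$ in total variation, each edge has an independent uniform offset and leads to a uniform socket or check entry. Hence $\bar\nu_n$ is within $O(1/n)$ of $q$ times a product of uniform laws on segments, where $q$ is the probability of the shape under independent offsets. The values of $q$ sum to one.

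**Step 1: A property of the graph.** For a binary array $a=(a_j(u))$ with $j\in[1:J]$ and $u\in[1:(N+1)n]$, put

$$\Lambda_a(\boldsymbol t)\triangleq\frac1n\sum_{s=1}^n\prod_{j=1}^Ja_j(t_j+s).$$

We claim that, almost surely,

$$\sup_a\Big|\int\Lambda_a\,d(\nu_n-\bar\nu_n)\Big|\to0.\tag{9}$$

Form $a'$ by keeping each nonzero entry of $a$ independently with probability $\zeta=n^{-1/(2J)}$. Then $n\Lambda_{a'}(\boldsymbol t)$ is binomial with parameters $n\Lambda_a(\boldsymbol t)$ and $\zeta^J$. The estimate $\hat\Lambda_{a'}=\min(1,\zeta^{-J}\Lambda_{a'})$ therefore has mean absolute error at most $n^{-1/4}$ at every $\boldsymbol t$. By Markov's inequality, for every code and every $a$, there is an $a'$ with at most $3\zeta J(N+1)n$ nonzero entries such that

$$\int|\hat\Lambda_{a'}-\Lambda_a|\,d(\nu_n+\bar\nu_n)\le6n^{-1/4}.$$

There are only $\exp(o(n))$ arrays that are this sparse.

The code is a function of finitely many independent uniform permutations of size $O(n)$. A transposition changes at most two edges, and hence the trees of a bounded number of roots. For fixed $a'$, it changes $\int\hat\Lambda_{a'}\,d\nu_n$ by $O(1/n)$. By the bounded-differences inequality for permutations [25], a deviation of size $\epsilon$ from the mean has probability at most $2\exp(-c\epsilon^2n)$, with $c>0$ independent of $a'$ and $n$.

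A union bound and the Borel–Cantelli lemma prove (9). We fix a code sequence for which (9) holds for every $\ell$ and every shape. This choice does not refer to any source. Taking $a\equiv1$ shows that the fraction of good roots tends to one.

**Step 2: Independence of the windows.** Now take any source. Let $\xi_t$ consist of the bits in the window at $t$ and their conditional law given $Y$ in that window. This is a stationary ergodic process in a compact space.

For Borel sets $E_1,\dots,E_J$, put $a_j(u)=\mathbb 1\{\xi_u\in E_j\}$. Stationarity gives

$$\Pr(\xi_{t_j}\in E_j\text{ for all }j)=\mathbb E\Lambda_a(\boldsymbol t).$$

By (9), averaging this probability over $\nu_n$ or over $\bar\nu_n$ gives the same limit. By the mean ergodic theorem on each segment, that limit is $q\prod_j\Pr(\xi_0\in E_j)$. Thus the window data converge weakly to independent copies of $\xi_0$.

Almost surely, each local conditional law gives positive mass to the true configuration. At such points all BP normalizers are positive, and the final belief is a continuous function of the window data. Hence the root bit and its belief converge in law to those of the tree with independent windows. On that tree, BP computes exact posteriors. Their laws obey (3) with $f^{[\ell]}$ in place of $f$.

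**Step 3: The bounds.** Let $Q$ be the belief assigned to the true value of the root. On the limiting tree, $\mathbb E[-\log_2Q]$ is the conditional entropy of the root. A decision error implies the closed event $Q\le\frac12$, whose probability on the tree is at most this entropy.

In the finite code, the average of $H(X_{k,t}\mid Y,S)$ is at most $\mathbb E[-\log_2((1-\eta)Q+\eta/2)]$ for any $\eta\in(0,1)$. Letting $n\to\infty$ and then $\eta\to0$ bounds its upper limit by the same tree entropy.

It remains to let $\ell\to\infty$. The DE iterates are nonincreasing in both the number of rounds and the window radius. If $y^L\downarrow y$, then

$$f(y)\preceq f^{[L]}(y^L)\preceq f^{[L_0]}(y^L)\qquad\text{for }L\ge L_0.$$

Letting $L\to\infty$ and then $L_0\to\infty$ shows that $f^{[L]}(y^L)\downarrow f(y)$. By induction, each iterate converges to the corresponding iterate of (3) as the radius grows. By monotonicity, the diagonal sequence converges to the fixed point of (3).

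The tree entropy for user $k$ in segment $j$ therefore tends to $H(v_{j,k}^{(\infty)}\circledast y_{j,k}^{(\infty)})$. Since $v_j^{(\infty)}\preceq b$ and $y_j^{(\infty)}\preceq g(b)$, the sum over $k$ is at most $e(b)$. ∎

## Appendix B: Proof of Lemma 5

Fix $\eta\in(0,1)$. The $nd_k$ sockets of user $k$ in segment $j$ form a *pool*. We generate observations in $O(n)$ steps. Each step makes an independent random request for sockets, and the request is filled with uniformly chosen unused sockets from the requested pools. There are two basic steps for user $k$.

- An *$\alpha$-check*, where $\alpha$ is a law on $[0:N]$, draws $r_k$ independent labels from $\alpha$. A label $j\ge1$ takes a socket from pool $j$, and the label $0$ leaves the entry empty. The step reveals the sum of the chosen bits.
- A *probe*, used only when $N=1$, observes one socket through $g(x)_k$.

We compare two schedules whose corresponding steps have the same expected demand on each pool. The total expected demand on a pool is at most $(1-\eta)nd_k$. We pass from one schedule to the other by replacing one step at a time.

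By Hoeffding's inequality, every intermediate schedule leaves at least $\eta n/2$ sockets in each pool, except with exponentially small probability. The exceptional event contributes $o(1)$ in total and is ignored. Given the requests, the sockets are assigned by uniform injections, so the order of the steps is irrelevant. We may thus perform the replaced step last. The change in expected entropy is then determined by the information that this last step provides.

**Step 1: Pinning.** In every schedule, also reveal the bits at $\tau$ independent uniform locations, where $\tau$ is uniform on $[0:\lceil\sqrt n\rceil-1]$. This changes the entropy by at most $\sqrt n$.

Condition on $Y$ and on the sockets and outputs of all steps except the last. Let $c_i\in[0,1]$ be the expected entropy of a uniformly chosen bit after $i$ uniformly chosen bits have been revealed. The sequence $c_i$ is nonincreasing. For $r$ further uniformly chosen bits, the expected relative entropy between their joint posterior and the product of their marginals is

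$$\mathbb E\sum_{i=0}^{r-1}(c_\tau-c_{\tau+i})\le r^2/\sqrt n.$$

By Pinsker's inequality, the bias of their sum differs from the product of their biases by $o(1)$ in mean. The same holds for bits chosen through unused sockets, because their law has bounded density with respect to uniform sampling. These errors are uniform over all replacements.

**Step 2: The information of a step.** Let $q_{j,p}\in[0,1]$ be the average of $\beta^{2p}$ over the unused sockets in pool $j$, where $\beta$ is the current posterior bias of the bit. Put $q_{0,p}=1$ and $r=r_k$. Sampling with replacement changes probabilities by $O(1/n)$. By Step 1 and the uniform continuity of $h_2$, an $\alpha$-check provides information

$$1-\sum_p\gamma_p\,\mathbb E\Big(\sum_j\alpha_jq_{j,p}\Big)^r+o(1).\tag{10}$$

A probe can be realized by adding $r-1$ fresh uniform bits to the probed bit, revealing the sum, and observing the fresh bits through $x_k$. With $m_p=m_p(x_k)$, it provides information

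$$\sum_p\gamma_p\,(1-\mathbb Eq_{1,p})\,m_p^{r-1}.\tag{11}$$

**Step 3: Proof of part 1.** Take $N=1$ and $\lfloor(1-\eta)nd_k\rfloor$ steps for user $k$. In the first schedule, each step is a check without empty entries with probability $1/r_k$, and does nothing otherwise. In the second, each step is a probe.

For $q,m\ge0$, convexity gives $q^r\ge rqm^{r-1}-(r-1)m^r$. By (10) and (11), a step of the first kind provides at most $\Phi_k(x)/r_k+o(1)$ more information than a probe.

The second schedule leaves entropy at least $nF(g(x))-o(n)$, because observing all sockets can only lower it. The first can be completed to the uncoupled ensemble with $\eta n\sum_k\rho_k+o(n)$ further checks on average. Each check removes at most one bit. Since $\Phi_k\ge0$, equation (6) gives

$$\mathcal E_{1,1}(n)\ge-U(x)-\eta\sum_k\rho_k-o(1).$$

Letting $n\to\infty$ and then $\eta\to0$ proves part 1.

**Step 4: Proof of part 2.** Let $\alpha^{(i)}$ be the uniform law on $[i-w+1:i]$, with labels outside $[1:N]$ replaced by $0$. Its average $\bar\alpha$ over $i\in[1:M]$ gives mass $1/M$ to each $j\in[1:N]$ and mass $(w-1)/M$ to $0$.

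Take $\lfloor(1-\eta)Mn\rho_k\rfloor$ steps for user $k$. In schedule A, each step is an $\bar\alpha$-check. In schedule B, each step is an $\alpha^{(i)}$-check with $i$ uniform on $[1:M]$. By (10) and Jensen's inequality, the entropy left by A is at most the entropy left by B plus $o(n)$.

To pass to the exact ensembles, note that an independent uniform word of length $O(n)$ can be coupled to a uniform balanced word with $O(\sqrt n)$ expected disagreements. This is done by relabeling randomly chosen surplus entries. The socket assignments can then be coupled to agree wherever the labels agree, since both restrict to uniform injections.

Thus, up to $O(\sqrt n)$ checks, B is the coupled ensemble with a fraction $\eta$ of its checks omitted. Likewise, the checks of A without empty entries form part of the uncoupled ensemble of length $nN$. The expected number of checks of A with an empty entry is at most $\kappa(w-1)n$. Each check changes the entropy by at most one bit, so

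$$\mathcal E_{1,1}(nN)\le\mathcal E_{N,w}(n)+\frac{\kappa(w-1)}N+\frac{\eta M}N\sum_k\rho_k+o(1).$$

Letting $n\to\infty$ and then $\eta\to0$ completes the proof. ∎
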